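\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\done}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Finsler metrisability of projective structures]{Finsler metrisability of projective structures and Hilbert's fourth problem in curved spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the cosine transform turns the search for Finsler metrics with the geodesics of a given projective structure into a search for first integrals of a distribution on the cotangent bundle. We use this to describe, in every dimension $n\geq3$, all Finsler metrics which share their geodesics with a given Riemannian metric. In dimension three we prove that a Finsler metrisable projective structure is locally Riemannian metrisable on a dense open set, which classifies three-dimensional Douglas metrics at generic points. In every dimension $n\geq 3$ we prove that a Douglas metric whose geodesic flow has no non-constant first integral is Riemannian up to a closed one-form.
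\end{abstract}
\maketitle

\section{Introduction}
A \emph{projective structure} $[\nabla]$ on a connected $n$-manifold $M$ is a class of torsion-free connections with common unparametrised geodesics. Bryant, Dunajski and Eastwood \cite{BDE} found out when, for $n=2$, these curves are the geodesics of a metric tensor. Their starting point is that such metrics correspond to the non-degenerate solutions of a linear system of finite type,
\begin{equation}\label{metr}
\nabla_a\sigma^{bc}=\delta_a^b\nu^c+\delta_a^c\nu^b,
\end{equation}
where $\nabla$ is chosen to preserve a volume density (see also \cite{EM}). Behind this problem lies a wider one, which belongs to the inverse calculus of variations:
\begin{itemize}
\item Which projective structures consist of the geodesics of a Finsler metric, and what are all the Finsler metrics with these geodesics?
\end{itemize}
Everything in this paper is $C^\infty$. A Finsler metric $F(x,y)$ is positive, smooth and strongly convex on $TM\setminus0$ and positively homogeneous of degree one in $y$. It is \emph{reversible} if it is even in $y$, and \emph{compatible} with $[\nabla]$ if it has the same unparametrised geodesics. Finsler metrics compatible with some projective structure are called \emph{Douglas metrics} \cite{BM}.

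Several cases of the question are classical. On a surface there is no local obstruction (see \cite{APB}). For the flat structure the question is Hilbert's fourth problem, solved in the reversible case by the integral formula of Busemann and Pogorelov \cite{Bus,Pog}. If $F$ is parallel for a linear connection, then Szab\'o \cite{Sz} showed that this connection is Riemannian, and described $F$ by holonomy invariants. If there are two compatible Riemannian metrics, they have the normal form of Levi-Civita \cite{LC}. Beyond this there are general integrability conditions \cite{Dou,Rap,BuMu,CMS} and results on special families, for example \cite{LSS,DY}. We know of no classification of Douglas metrics in any dimension above two, nor of the Finsler metrics compatible with a general Riemannian metric. The linear system to be solved is not of finite type, so the method of \cite{BDE} does not apply to it.

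Our first result replaces that system by a Frobenius problem. Fix a connection $\nabla$ in the class which preserves a volume density, and let $\nabla_a$ also denote the horizontal derivative of functions on $TM$ or $T^*M$. We call a function $f(x,\xi)$ on $T^*M\setminus0$ a \emph{conormal integral} if
\begin{equation}\label{conormal}
\xi\wedge\nabla f=0,\qquad\text{that is,}\qquad \xi_a\nabla_bf=\xi_b\nabla_af .
\end{equation}
Thus $f$ is constant along every parallel covector field which annihilates the velocity of the underlying curve. For $\mu(x,\xi)$ even and homogeneous of degree $-n-1$ in $\xi$, put
\[
(\CC\mu)(x,y)=\int_{S_x}|\xi(y)|\,\mu(x,\xi)\,\omega ,
\]
where $S_x$ is any sphere about $0\in T_x^*M$ and $\omega$ is the contraction of the Euler field with the volume density. We say that $\mu$ is \emph{admissible} if
\begin{equation}\label{pos}
\int_{S_x\cap y^\perp}\xi(X)^2\mu(x,\xi)>0\qquad\text{for all linearly independent }X,y\in T_xM .
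\end{equation}
Positive functions are admissible, but admissible functions may change sign.

\begin{theorem}\label{thm_corr}
Let $n\geq2$. The map $\CC$ is a bijection from the even admissible conormal integrals of degree $-n-1$ onto the reversible Finsler metrics compatible with $[\nabla]$. Every compatible Finsler metric $F$, reversible or not, has an associated conormal integral $\mu_F$ of degree $-n-1$. It determines $F$ up to adding a closed one-form, and its even part corresponds to the compatible metric $\frac12(F(x,y)+F(x,-y))$.
\end{theorem}

The solutions of (\ref{metr}) are exactly the conormal integrals which are quadratic in $\xi$.

We next solve Hilbert's fourth problem on an arbitrary Riemannian manifold $(M,g)$. Here $\nabla$ is the Levi-Civita connection, and we can write $\mu=|\xi|^{-n-1}\phi$ with $\phi$ a conormal integral of degree zero. For a number $B$ define a connection on $T^*M\oplus\R$ by
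\begin{equation}\label{cone}
D^B_a(\xi_b,s)=(\nabla_a\xi_b+Bs\,g_{ab},\ \nabla_as-\xi_a).
\end{equation}

\begin{theorem}\label{thm_riem}
Let $(M,g)$ be a Riemannian manifold of dimension $n\geq3$. A smooth function $\phi$ on $T^*M\setminus0$, homogeneous of degree zero, is a conormal integral if and only if, near every point of a dense open subset of $T^*M\setminus 0$, it has one of two forms:
\begin{itemize}
\item[(A)] $\phi(x,\xi)=\Phi(x,\xi,0)$, where the function $\Phi(x,\xi,s)$ is invariant under the parallel transport of $D^B$ for some constant $B$;
\item[(B)] $\phi(x,\xi)=f\big(\sigma^{ab}\xi_a\xi_b/|\xi|^2\big)$, where $\sigma$ is a local solution of {\rm(\ref{metr})} and $f$ is a function of one variable.
\end{itemize}
\end{theorem}

If $g$ has constant curvature $B$ then $D^B$ is flat, and (A) is the Busemann--Pogorelov solution. If $B=0$ and $\Phi$ is independent of $s$, it is Szab\'o's. Form (B) contains Levi-Civita's metrics and their superpositions.

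In dimension three, which is the dimension treated by Douglas \cite{Dou}, the Riemannian metric need not be assumed. We obtain a projective version of Szab\'o's theorem.

\begin{theorem}\label{thm_three}
If a three-dimensional projective structure is compatible with a Finsler metric, then every point of a dense open subset of $M$ has a neighbourhood on which it is compatible with a Riemannian metric.
\end{theorem}

Theorems \ref{thm_corr}--\ref{thm_three} together classify three-dimensional Douglas metrics at generic points. They also show that the obstructions of \cite{DE} to the existence of a metric tensor rule out every Finsler metric. Nothing of the kind holds on surfaces, where the obstruction of \cite{BDE} is generically non-zero. In all higher dimensions we have a global result.

\begin{theorem}\label{thm_global}
Let $F$ be a Douglas metric on a connected manifold of dimension $n\geq3$. Suppose that every smooth first integral of its geodesic flow on the unit tangent bundle is constant; for instance, suppose that the flow has a dense orbit. Then $F=\sqrt{g}+\beta$, where $g$ is a Riemannian metric and $\beta$ is a closed one-form.
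\end{theorem}

We do not prove Theorem \ref{thm_three} for $n\geq4$. There the local question remains open for structures that are not already known to be Riemannian.

Theorem \ref{thm_corr} is proved in Section \ref{sec_linear}, and the consistency conditions of (\ref{conormal}) are derived in Section \ref{sec_prol}. Sections \ref{sec_three}, \ref{sec_riem} and \ref{sec_sections} contain the proofs of Theorems \ref{thm_three}, \ref{thm_riem} and \ref{thm_global}. In Section \ref{sec_examples} we give examples and settle Hilbert's fourth problem for the rank one symmetric spaces of non-constant curvature.

Some ideas are borrowed. The constant $B$, and the device of comparing two solutions through the pair symmetry of the curvature, come from the work of Kiosak and Matveev \cite{KM} on (\ref{metr}). The connection (\ref{cone}) is that of the metric cone, as in \cite{MM}. Quadratic vector fields tangent to a convex body were studied for another purpose in \cite{IMN}. Section \ref{sec_sections} uses two arguments devised for Banach's isometric subspace problem: that of Gromov \cite{Gr}, and a degree argument which we recall from Lu and Yang \cite{LY}. We give both in full, since our $\mu$ need not define a convex body.

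\section{Linear System}\label{sec_linear}
Write $\p_a=\p/\p y^a$. The horizontal derivative commutes with $\p_a$ and annihilates the tautological tensors $y^a$ and $\xi_a$. Along a geodesic of $\nabla$ the Euler--Lagrange expression of $F$ is $E_b=y^a\nabla_a\p_bF-\nabla_bF$. If we put
\[
S_{ab}=\nabla_a\p_bF-\nabla_b\p_aF,
\]
then $E_b=y^aS_{ab}$ and $\p_aE_b-\p_bE_a=2S_{ab}$. So $F$ is compatible if and only if $S_{ab}=0$. This is Rapcs\'ak's equation \cite{Rap}. It is linear, and it holds for $F$ if and only if it holds for the even and odd parts of $F$.

We use the following standard facts (\cite[\S7.1]{Hor}, \cite[Chapter 3]{Kol}).
\begin{itemize}
\item The Fourier transform $\hat F$ of a function which is homogeneous of degree one and smooth away from the origin is homogeneous of degree $-n-1$ and smooth away from the origin.
\item The cosine transform $\CC$ is an isomorphism between smooth even functions of degrees $-n-1$ and $1$. Away from the origin $\widehat{\CC\mu}=-c_n\mu$, with $c_n>0$.
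\item The Hessian of $\CC\mu$ at $y$, evaluated on $X$, is a positive multiple of the integral (\ref{pos}).
\end{itemize}

\noindent{\bf Proof of Theorem \ref{thm_corr}.}
Take the Fourier transform in each tangent space. Parallel transport is linear and preserves volume, so this commutes with $\nabla_a$, and
\begin{equation}\label{fourier}
\hat S_{ab}=i\,(\xi_b\nabla_a\hat F-\xi_a\nabla_b\hat F).
\end{equation}
For $\xi\neq0$ write $\hat F=-c_n(\mu_++i\mu_-)$ with $\mu_\pm$ real, so that $\mu_+$ is even and $\mu_-$ is odd. Put $\mu_F=\mu_++\mu_-$.

If $F$ is compatible then $\mu_\pm$ are conormal integrals by (\ref{fourier}). The even part of $F$ is a compatible Finsler metric equal to $\CC\mu_+$, so $\mu_+$ is admissible. If two compatible metrics have the same $\mu_F$, their difference is polynomial in $y$, hence a one-form, and $S_{ab}=0$ says that it is closed.

Conversely, let $\mu$ be an even admissible conormal integral of degree $-n-1$. Then $F=\CC\mu$ is even and its Hessian is positive definite modulo $y$, so it is a reversible Finsler metric. By (\ref{fourier}), $\hat S_{ab}$ is supported at the origin, so $S_{ab}$ is a polynomial in $y$. It is odd and of degree zero, so it vanishes.\done

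For $f=\sigma^{ab}\xi_a\xi_b$, equation (\ref{conormal}) says that $\nabla_af$ is $\xi_a$ times a linear function. This is (\ref{metr}). If $\sigma$ is positive definite, a linear change of variables shows that $\CC(\sigma^{-(n+1)/2})$ is a Riemannian norm. So a positive definite quadratic conormal integral gives a compatible Riemannian metric.

\section{Prolongation and Consistency}\label{sec_prol}
Define the curvature by $[\nabla_a,\nabla_b]X^c=R_{ab}{}^c{}_dX^d$. On functions on $T^*M$ the commutator of horizontal derivatives is
\[
(R\cdot f)_{ab}=R_{ab}{}^c{}_d\,\xi_c\,\frac{\p f}{\p\xi_d}.
\]
A conormal integral satisfies $\nabla_af=\xi_a\nu$ for some function $\nu$. Differentiating and skewing gives
\begin{equation}\label{consist}
\xi\wedge(R\cdot f)=0 .
\end{equation}
We shall twice deduce from (\ref{consist}) that $f$ depends on $\xi$ only through two quadratic forms. The next lemmas deal with that situation. From now on $n\geq3$.

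\begin{lemma}\label{lem_lin}
If $L,L'$ are symmetric matrices, $L$ is not scalar, and $\xi\wedge L\xi\wedge L'\xi=0$ for all $\xi$, then $L'$ is a combination of $L$ and the identity.
\end{lemma}
\noindent{\bf Proof.}
Let $\xi_1,\xi_2$ be eigenvectors of $L$ with different eigenvalues. Taking $\xi=\xi_1+t\xi_2$ for all $t\neq0$ shows that $L'$ preserves their span, so $L'\xi_1\in\mathrm{span}(\xi_1,\xi_2)$. If $\xi_2$ can be chosen in two independent ways, then $\xi_1$ is an eigenvector of $L'$. Otherwise $L$ has two eigenspaces and one is the line through $\xi_2$. That line is then $L'$-invariant by the case just treated, and $\xi_1$ is again an eigenvector by symmetry. So $L'$ is scalar on each eigenspace of $L$. Taking $\xi$ to be a sum of three eigenvectors shows that these scalars depend affinely on the eigenvalues.\done

Let $\PP$ be a smooth rank two bundle of quadratic forms in $\xi$ over $U\subset M$, with a frame $Q_1,Q_2$ such that $Q_1$ is positive definite. Call $Q\in\PP_x$ \emph{good} if one, and hence every, extension of $Q$ to a section satisfies at $x$
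\[
\xi\wedge\nabla Q=\xi\wedge(\alpha^1Q_1+\alpha^2Q_2)\qquad\text{for some }\alpha^1,\alpha^2\in T_x^*M .
\]
The good elements form a linear subspace. Call $\xi_0$ \emph{generic} if $Q_2(\xi_0)/Q_1(\xi_0)$ is not an eigenvalue of $Q_2$ relative to $Q_1$. The generic covectors form a dense open set, on which $dQ_1\wedge dQ_2\neq0$ along the fibre.

\begin{lemma}\label{lem_pencil}
{\rm(i)} Suppose that a conormal integral has the form $m(x,Q_1,Q_2)$ near a generic $\xi_0\in T_x^*M$. Let $m_i$ be the value of $\p m/\p Q_i$ at that point. Then $m_1Q_1+m_2Q_2$ is good.

{\rm(ii)} Suppose that all elements of $\PP$ are good and that $\xi\wedge(R\cdot Q_i)=0$ for $i=1,2$. Then $\PP$ has local frames consisting of conormal integrals. In such a frame, any conormal integral of the form $m(x,Q_1,Q_2)$ is, near a generic covector, a function of $Q_1,Q_2$ alone.
\end{lemma}
\noindent{\bf Proof.}
(i) Put $a_i=Q_i(\xi_0)$ and $q=a_2Q_1-a_1Q_2$. On the level set $Q_i=a_i$ near $\xi_0$, the derivatives $m_i$ and $\alpha=d_xm$ are constant. By (\ref{conormal}), the cubic
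\[
T=\xi\wedge\big(\alpha\,Q_1/a_1+m_1\nabla Q_1+m_2\nabla Q_2\big)
\]
vanishes there, and so on an open piece of the cone $q=0$. The form $q$ is non-degenerate and $n\geq3$, so $q$ is irreducible and this piece is Zariski dense in the cone. Hence $T=q\lambda$, where $\lambda$ is a two-form linear in $\xi$. Since $\xi\wedge\lambda=0$, exactness of the Koszul complex gives $\lambda=\xi\wedge\alpha'$ with $\alpha'$ constant. This proves (i).

(ii) We first note that if $\alpha^1,\alpha^2$ are forms of degree one or two, then
\begin{equation}\label{unique}
\xi\wedge(\alpha^1Q_1+\alpha^2Q_2)\equiv0\quad\Longrightarrow\quad\alpha^1=\alpha^2=0 .
\end{equation}
Indeed the irreducible quadric $Q_1$ must divide the linear expression $\xi\wedge\alpha^2$, which therefore vanishes.

So there is a unique, and smooth, matrix of one-forms $\theta$ with
\[
\nabla_aQ_i=\theta_{ai}{}^jQ_j+\xi_a\nu_i .
\]
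It defines a connection on $\PP$ whose parallel sections are the conormal integrals lying in $\PP$. Differentiating and skewing gives $\xi\wedge(R\cdot Q_i)=\xi\wedge\Theta_i{}^jQ_j$, where $\Theta$ is the curvature of this connection. By (\ref{unique}), $\Theta=0$, so parallel frames exist. In such a frame (\ref{conormal}) for $m$ reads $\xi\wedge d_xm=0$ along each level set of $(Q_1,Q_2)$. The level sets are not contained in lines, so $d_xm=0$.\done

\section{Three Dimensions}\label{sec_three}
For $n=3$, condition (\ref{consist}) says that $f(x,\cdot)$ is annihilated by the quadratic vector field
\[
v=\epsilon^{abc}\xi_aR_{bc}{}^e{}_d\,\xi_e\,\frac{\p}{\p\xi_d}
\]
on $T^*_xM$. It is divergence free, by the Bianchi identity and $R_{bc}{}^d{}_d=0$. For a Riemannian metric it is the vector field of the Euler top. We show that a Finsler metric forces it to be of the same kind.

\begin{lemma}\label{lem_top}
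Let $v\neq0$ be a divergence free homogeneous quadratic vector field on $\R^3$. Suppose that $v\mu=0$ for a smooth, even, admissible function $\mu$ of degree $-4$ on $\R^3\setminus0$. Then $v$ has two linearly independent quadratic first integrals, one of which is positive definite.
\end{lemma}
\noindent{\bf Proof.}
By admissibility $\mu$ does not vanish identically on any plane through the origin. We also use the following remark, in $\R^3$ and in planes. If a linear vector field $A$ annihilates a non-zero continuous function of negative degree, then $A$ is skew for some inner product. This is because the sets $|\mu|\geq c>0$ are bounded, so an open set of orbits of $e^{tA}$ is bounded.

Suppose first that $v$ vanishes on a plane $\xi_1=0$. Then $v=\xi_1A$ with $A$ linear and $A\mu=0$, so $A$ preserves a positive definite form. Also $0=\operatorname{div}v=A\xi_1$, so $\xi_1^2$ is a second integral. From now on we assume that $v$ vanishes on no plane.

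\smallskip
\emph{Step 1: there are two invariant planes.}
Let $E$ be the Euler field. The two-form $\mu\,\iota_v(d\xi_1\wedge d\xi_2\wedge d\xi_3)$ is closed and invariant under dilations. Its contraction with $E$ is therefore a closed one-form on $S^2$. Integrating over a great circle gives
\[
\int_{S^2\cap y^\perp}\tau_y\,\mu=0,\qquad\text{where}\quad\tau_y=y(v)|_{y^\perp}.
\]
So the quadratic form $\tau_y$ is trace free for the conformal structure which the positive definite tensor (\ref{pos}) defines on $y^\perp$. Thus $\tau$ is a section of a plane bundle over the sphere of all $y$, and the Euler number of that bundle is $\pm4$. The zeros of $\tau$ are the invariant planes of $v$, each occurring twice.

Let $y_0^\perp=\{\xi_1=0\}$ be invariant. Write $v\xi_1=\xi_1\ell$, and let $w$ be the restriction of $v$ to the plane. The derivative of $\tau$ at $y_0$ in the direction $J$ is $J(w-\ell E)$. If this were zero for all $J$, then $w=\ell E$ on the plane. Then $0=w\mu=-4\ell\mu$ there, and so $w=0$, which we excluded. So the derivative is non-zero, and an isolated zero of $\tau$ has index $0$ or $\pm1$. One invariant plane cannot account for the Euler number, so there are at least two. In suitable coordinates
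\[
v=\xi_1\ell_1\frac{\p}{\p\xi_1}+\xi_2\ell_2\frac{\p}{\p\xi_2}+q\frac{\p}{\p\xi_3},
\]
with $\ell_i$ linear and $q$ quadratic.

\smallskip
\emph{Step 2: $v$ vanishes at $e=(0,0,1)$.}
Put $\kappa=q(e)$ and $\lambda_i=\ell_i(e)-\kappa$. Then $\operatorname{div}v=0$ gives $\lambda_1+\lambda_2=-4\kappa$. If $\kappa\neq0$ we may assume that $\kappa\lambda_2<0$.

On the projective line $\xi_1=0$ the equation $w\mu=0$ is a first order linear ODE. Its singular points are the zeros of the cubic $E\wedge w$. On each arc between them, $\mu$ vanishes either identically or nowhere. Near $e$ put $t=\xi_2/\xi_3$ and $\mu=\xi_3^{-4}m(t)$. The ODE is
\[
(\lambda_2t+O(t^2))\,m'=4(\kappa+O(t))\,m .
\]
So $e$ is a simple zero of the cubic, and non-zero solutions grow like $|t|^{4\kappa/\lambda_2}$. The exponent is negative, so $\mu$ vanishes on the arcs adjacent to $e$.

Hence there is a further arc, on which $\mu\neq0$, and the cubic has three simple real zeros. At an end of that arc, $\mu$ is asymptotic to a non-zero multiple of a power of the distance on one side, and is identically zero on the other. This contradicts smoothness. So $\kappa=0$.

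\smallskip
\emph{Step 3: the normal form.}
On the plane $\xi_1=0$ we now have $w=\xi_2A$, where $A\neq0$ is linear, $A\xi_2=\ell_2$ and $A\mu=0$. So $A$ is trace free and has no real eigenvector. In particular $\ell_2(e)\neq0$, and on this plane $0=\operatorname{div}v=\ell_1+\ell_2$. The same holds on $\xi_2=0$, so $\ell_1+\ell_2=0$ everywhere.

Take $\xi_3=\ell_1$ as the third coordinate. Then $\operatorname{div}v=0$ says that $q$ is independent of $\xi_3$, and
\[
v=\xi_1\xi_3\frac{\p}{\p\xi_1}-\xi_2\xi_3\frac{\p}{\p\xi_2}+(-a\xi_1^2+\lambda\xi_1\xi_2+b\xi_2^2)\frac{\p}{\p\xi_3}.
\]
Here $a,b>0$, because the two linear fields have no real eigenvectors.

Expand $\mu=\mu_0+\xi_1\mu_1+O(\xi_1^2)$. We have $A=-\xi_3\,\p/\p\xi_2+b\xi_2\,\p/\p\xi_3$, and so $\mu_0=c(\xi_3^2+b\xi_2^2)^{-2}$ with $c\neq0$. The terms of $v\mu=0$ which are linear in $\xi_1$ give
\[
\xi_3\mu_1+\xi_2A\mu_1+\lambda\xi_2\frac{\p\mu_0}{\p\xi_3}=0 .
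\]
Hence $\mu_1=\xi_2m_1$ with $m_1$ smooth near $e$, and $\xi_2Am_1=-\lambda\,\p\mu_0/\p\xi_3$. Evaluating at $e$ gives $\lambda=0$. Therefore $a\xi_1^2+b\xi_2^2+\xi_3^2$ and $\xi_1\xi_2$ are first integrals.\done

\noindent{\bf Proof of Theorem \ref{thm_three}.}
Theorem \ref{thm_corr} provides an even admissible conormal integral $\mu$ of degree $-4$. If $v=0$ on an open set, the Koszul complex gives $R_{ab}{}^c{}_d=\delta_a^c\mathrm{P}_{bd}-\delta_b^c\mathrm{P}_{ad}$. The projective Weyl tensor then vanishes, so the structure is flat there and locally compatible with a Euclidean metric.

Let $M_0$ be the set of points $x$ at which $\mu(x,\cdot)=\sigma^{-2}$ for a positive definite quadratic form $\sigma$. In the interior of $M_0$, $\sigma$ is a conormal integral and we are done. It remains to treat an open set $U$ on which $v\neq0$ and in which $U\setminus M_0$ is dense.

By Lemmas \ref{lem_top} and \ref{lem_lin}, the quadratic first integrals of $v$ at each point of $U$ form a space of dimension exactly two. They therefore form a smooth bundle $\PP$, and each fibre contains a definite form. Since $v\mu=0$, we have $\mu=m(x,Q_1,Q_2)$ near each generic covector at which $v\neq0$. At such a covector $\xi$, Lemma \ref{lem_pencil}(i) provides a good form $\sigma_\xi$ whose fibre differential at $\xi$ is $d\mu$. By homogeneity $\sigma_\xi(\xi)=-2\mu(\xi)$.

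Suppose that at $x\in U$ all these forms are multiples of one form $\sigma$. Then $\sigma\,d\mu+2\mu\,d\sigma=0$ on a dense subset of the open set $\{\mu\neq0\}\subset T^*_xM\setminus0$. So $\mu\sigma^2$ is a non-zero constant on each component of this set. Such a component has no boundary point in $T_x^*M\setminus0$, so it is all of $T_x^*M\setminus0$. Hence $\sigma$ is definite, and by admissibility $x\in M_0$.

So all of $\PP_x$ is good for $x\in U\setminus M_0$. By (\ref{unique}) this is a closed condition, so it holds throughout $U$. By Lemma \ref{lem_pencil}(ii), $\PP$ is spanned near each point by quadratic conormal integrals. One of them is positive definite at that point, and hence nearby.\done

\section{Riemannian Projective Structures}\label{sec_riem}
Now let $\nabla$ be the Levi-Civita connection of $g$, and identify vectors with covectors. The curvature is a symmetric operator on $\Lambda^2V$, where $V=T_xM$, and it equals $B\cdot\mathrm{Id}$ for constant curvature $B$. Let $\eta$ be the fibre gradient of $\phi$, so that $\eta\perp\xi$. Then $R\cdot\phi=R(\xi\wedge\eta)$, and (\ref{consist}) says that $\eta$ lies in
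\[
K(\xi)=\{\eta\perp\xi:\ R(\xi\wedge\eta)\in\xi\wedge V\}.
\]

\begin{lemma}\label{lem_alg}
Suppose that $K(\xi)\neq0$ on an open set of $\xi$. Then one of the following holds for all $\xi$ in a Zariski open set.
\begin{itemize}
\item[(a)] $R(\xi\wedge\eta)=B\,\xi\wedge\eta$ for all $\eta\in K(\xi)$, with $B$ independent of $\xi$.
\item[(b)] $K(\xi)\subset\mathrm{span}(\xi,L\xi)$, where $L$ is a fixed non-scalar endomorphism, either symmetric or skew.
\end{itemize}
\end{lemma}
\noindent{\bf Proof.}
On a Zariski open set, $K(\xi)$ is spanned by finitely many non-zero homogeneous polynomial sections $\eta_i(\xi)$. Write $R(\xi\wedge\eta_i)=\xi\wedge\beta_i$ with $\beta_i\perp\xi$. After multiplying $\eta_i$ by $|\xi|^2$ we may assume that $\beta_i$ is polynomial too. For $\xi\perp\xi'$ the symmetry of $R$ gives
\begin{equation}\label{twopoint}
\la\eta_j(\xi'),\xi\ra\,\la\beta_i(\xi),\xi'\ra=\la\eta_i(\xi),\xi'\ra\,\la\beta_j(\xi'),\xi\ra .
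\end{equation}

We work in the bigraded ring $\R[\xi,\xi']/(\la\xi,\xi'\ra)$. It has unique factorisation by Nagata's criterion: for $n\geq3$ the element $\xi_1$ is prime, and inverting it gives a localised polynomial ring. By (\ref{twopoint}), the fraction
\[
\rho=\frac{\la\beta_i(\xi),\xi'\ra}{\la\eta_i(\xi),\xi'\ra}
\]
is independent of $i$ and is symmetric in $\xi$ and $\xi'$. It has bidegree $(0,0)$.

Let $a$ be the denominator of $\rho$ in lowest terms. It divides each $\la\eta_i(\xi),\xi'\ra$, so it has degree at most one in $\xi'$. It is preserved up to sign by the exchange of $\xi$ and $\xi'$, so its bidegree is $(0,0)$ or $(1,1)$. In the first case $\rho$ is a constant $B$, and (a) holds. In the second case $a=\la L\xi,\xi'\ra$, where $L$ can be taken symmetric or skew. Then $\la\eta_i(\xi),\xi'\ra=f_i(\xi)\,a$ for all $\xi'\perp\xi$, which gives (b).\done

We say that a function of degree zero on $V\setminus 0$, with gradient $\eta$, is \emph{quadratic on} an open set $\Sigma\subset V\setminus0$ if $\xi\wedge\eta\wedge L\xi=0$ on $\Sigma$ for some non-scalar symmetric $L$. We identify $\so(V)$ with $\Lambda^2V$ by $(a\wedge b)z=\la b,z\ra a-\la a,z\ra b$.

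\begin{lemma}\label{lem_group}
Let $\phi$ have degree zero and nowhere vanishing gradient $\eta$ on an open set $\Sigma\subset V\setminus0$. Suppose that $\phi$ is annihilated on $\Sigma$ by a subalgebra $\hh\subset\so(V)$, and that some $b\neq0$ satisfies
\begin{equation}\label{bcond}
b\wedge\eta(\xi)\in\hh+\xi\wedge V\qquad\text{for all }\xi\in\Sigma .
\end{equation}
Then $\phi$ is quadratic on some non-empty open subset of $\Sigma$.
\end{lemma}
\noindent{\bf Proof.}
The vectors $b$ which satisfy (\ref{bcond}) form a subspace $V_1$. Shrink $\Sigma$ until $V_1$ can grow no further. We have $\eta(h\xi)=h\eta(\xi)$ for $h\in\exp\hh$ near the identity, so $V_1$ is $\hh$-invariant. Put $V_2=V_1^\perp$, so that $\hh\subset\Lambda^2V_1\oplus\Lambda^2V_2$, and denote components by subscripts. Invariance of $\phi$ means that $\xi\wedge\eta\perp\hh$. For $b\in V_1$ choose $\Omega_b=b\wedge\eta+\xi\wedge\gamma\in\hh$.

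\smallskip
\emph{Case $\dim V_1=1$.}
Here $\hh\subset\Lambda^2V_2$. Let $\xi=tb+\xi_2$ with $t\neq0$. Modulo $\xi\wedge V$ we have $b\wedge\eta\equiv-t^{-1}\xi_2\wedge\eta_2$. Since $\xi\wedge V$ meets $\Lambda^2V_2$ trivially, $\Omega_b=-t^{-1}\xi_2\wedge\eta_2$. This bivector lies in $\hh$ and is orthogonal to $\hh$, so it is zero. Hence $\eta\in\mathrm{span}(\xi_1,\xi_2)$ for generic $\xi$, and we take $L$ to be the projection onto $V_1$.

\smallskip
\emph{Case $2\leq\dim V_1<n$.}
Let $\xi_1,\xi_2\neq0$ and take $b$ independent of $\xi_1$. The mixed component of $\Omega_b$ vanishes:
\[
b\otimes\eta_2+\xi_1\otimes\gamma_2-\gamma_1\otimes\xi_2=0 .
\]
This forces $\eta_2=c\,\xi_2$ and $\gamma\equiv cb$ modulo $\xi$. So $\Omega_b=b\wedge(\eta-c\xi)$, where $0\neq\eta-c\xi\in V_1$. As $b$ varies these elements generate $\so(V_1)$. Hence $\eta_1$ is parallel to $\xi_1$, and again $\eta\in\mathrm{span}(\xi_1,\xi_2)$.

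\smallskip
\emph{Case $V_1=V$.}
Fix $\xi$, put $T=\{\xi,\eta\}^\perp$, and let $H$ be the Hessian of $\phi$ at $\xi$. Invariance of $\phi$ gives $HY\xi=Y\eta$ for all $Y\in\hh$, and shows that $Y$ commutes with $H$ if $Y\xi=0$.

Let $b\in T$ and take $\gamma\perp\xi$. From $\Omega_b\perp\xi\wedge\eta$ we get $\gamma\in T$, and $Y=\Omega_b$ gives $|\xi|^2H\gamma=-|\eta|^2b$. So $H$ maps $T$ isomorphically to itself. For an orthonormal basis $b_i$ of $T$ consisting of eigenvectors of $H$, we obtain
\[
b_i\wedge p_i\in\hh,\qquad p_i=\eta-k_i\xi ,
\]
where $k_i$ is a fixed non-zero multiple of the inverse eigenvalue.

For $i\neq j$ the commutator of two such elements is $\pm\la p_i,p_j\ra\,b_i\wedge b_j$. It fixes $\xi$, so it commutes with $H$. Hence $p_i\perp p_j$ whenever $k_i\neq k_j$. The $p_i$ lie in a plane, so the $k_i$ take at most two values. Let $S$ be the span of $p_1$ and of those $b_i$ for which $k_i=k_1$. Our elements generate $\so(S)\oplus\so(S^\perp)$, and we take $L$ to be the projection onto $S$.\done

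\noindent{\bf Proof of Theorem \ref{thm_riem}.}
For any function $B(x)$, formula (\ref{cone}) defines a connection. Its horizontal derivative on functions $\Phi(x,\xi,s)$ is
\[
D_a\Phi=\nabla_a\Phi-Bs\,g_{ab}\frac{\p\Phi}{\p\xi_b}+\xi_a\frac{\p\Phi}{\p s}.
\]
Setting $s=0$ shows that functions of the form (A) satisfy (\ref{conormal}). So do those of the form (B), and sufficiency follows by continuity.

For necessity it is enough to find, inside any non-empty open subset of $T^*M\setminus0$, another one on which $\phi$ has one of the two forms. In an orthonormal frame take the set to be $U\times\Sigma$, with both factors connected. If $\eta\equiv0$ there, then $\phi$ is constant by (\ref{conormal}). So we shrink the set and assume that $\eta\neq0$ on it.

\smallskip
\emph{Step 1: form {\rm(B)}.}
For an open set $\Sigma'\subset\Sigma$, let $U(\Sigma')$ be the set of $x\in U$ such that $\phi(x,\cdot)$ is quadratic on $\Sigma'$. It is closed, as we may take $L$ trace free and of unit norm.

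Suppose that some $U(\Sigma')$ has interior. By Lemma \ref{lem_lin}, the trace free $L$ is unique up to scale, so it can be chosen locally smooth in $x$. Let $\PP$ be spanned by $Q_1=|\xi|^2$ and $Q_2=\la L\xi,\xi\ra$. Near a generic covector $\phi=m(x,Q_1,Q_2)$ with $\p m/\p Q_2\neq0$. Since $Q_1$ is good, Lemma \ref{lem_pencil}(i) shows that all of $\PP$ is good. Also $\xi\wedge(R\cdot Q_2)=0$, because $\eta\in K(\xi)$ on an open set. By Lemma \ref{lem_pencil}(ii), $\phi$ is locally a function of $|\xi|^2$ and of a solution of (\ref{metr}). By homogeneity it has the form (B).

\smallskip
\emph{Step 2: the function $B$.}
Otherwise we apply Baire's theorem to a countable base of sets $\Sigma'$. It gives a dense set $U_0\subset U$ of points $x$ at which $\phi(x,\cdot)$ is quadratic on no open subset of $\Sigma$. Apply Lemma \ref{lem_alg} at $x\in U_0$. Alternative (b) with $L$ symmetric is excluded by the definition of $U_0$.

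If $L$ is skew, then $\eta$ is parallel to $L\xi$ wherever $L\xi\neq0$, on the whole unit sphere. Along a great circle $\la L\xi,\dot\xi\ra$ is constant. So if $L\xi_0\neq0$, then $\phi$ is constant on the great hypersphere $(L\xi_0)^\perp$ through $\xi_0$. Any two of these meet, so $\phi(x,\cdot)$ is constant. This contradicts $\eta\neq0$.

Thus (a) holds at each $x\in U_0$. The sectional curvature of the plane $\xi\wedge\eta$ is smooth on $U\times\Sigma$ and is independent of $\xi$ over $U_0$. It is therefore a smooth function $B(x)$ on $U$. Put $Z=R-B\cdot\mathrm{Id}$. For $x\in U_0$ and generic $\xi$ we have
\begin{equation}\label{key}
Z(\xi\wedge w)\in\xi\wedge V\quad\Longrightarrow\quad Z(\xi\wedge w)=0 .
\end{equation}
In particular $Z(\xi\wedge\eta)=0$ on $U\times\Sigma$.

\smallskip
\emph{Step 3: $B$ is constant.}
Shrinking the set, choose a vector field $Y$ with $\xi(Y)\neq0$ on $U\times\Sigma$. Its $D^B$-horizontal lift is transverse to the hypersurface $s=0$. Extend $\phi$ off this hypersurface to a function $\Phi$ with $Y^aD_a\Phi=0$, and put $\Phi_a=D_a\Phi$. By (\ref{conormal}), $\Phi_a$ is a multiple of $\xi_a$ at $s=0$, so it vanishes there. Computing the curvature of (\ref{cone}) gives
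\begin{equation}\label{curv}
D_a\Phi_b-D_b\Phi_a=\big(Z(\xi\wedge N)-s\,dB\wedge N\big)_{ab},
\end{equation}
where $N$ is the gradient of $\Phi$ with respect to $\xi$.

Suppose that $\Phi_a=s^kP_a+O(s^{k+1})$ with $k\geq1$. The left side of (\ref{curv}) is then $ks^{k-1}\xi\wedge P+O(s^k)$. Since $P(Y)=0$, the equation $\xi\wedge P=0$ implies $P=0$.

For $k=1$ we obtain $\xi\wedge P=Z(\xi\wedge\eta)=0$. We may therefore take $k=2$, which gives
\[
2\,\xi\wedge P=Z(\xi\wedge\p_sN)-dB\wedge\eta\qquad\text{at }s=0 .
\]
Let $\hh$ be the Lie algebra generated by the image of $Z$ at $x$. It annihilates $\phi$ on $\Sigma$, since $Z$ is symmetric and $Z(\xi\wedge\eta)=0$. The last equation is (\ref{bcond}) with $b=dB$. By Lemma \ref{lem_group}, $dB=0$ on $U_0$, and so $B$ is constant.

\smallskip
\emph{Step 4: form {\rm(A)}.}
For every $k$, equation (\ref{curv}) now gives $k!\,\xi\wedge P=Z(\xi\wedge\p_s^{k-1}N)$ at $s=0$. By (\ref{key}) and continuity, $P=0$. So $\Phi_a$ vanishes to infinite order along $s=0$. All iterated brackets of horizontal vector fields therefore annihilate $\Phi$ on that hypersurface. In particular the infinitesimal holonomy algebra of $D^B$ does.

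Shrink $U$ so that this algebra has constant dimension. It then coincides with the local holonomy algebra, and is preserved by parallel transport \cite[Chapter II, \S10]{KN}. Transporting along $Y$ shows that it annihilates $\Phi$ near $s=0$. So both sides of (\ref{curv}) vanish there, and
\[
Y^aD_a\Phi_b=Y^aD_b\Phi_a=-(\nabla_bY^a)\,\Phi_a .
\]
This is a linear ODE along the lift of $Y$, with zero initial data. Hence $\Phi_a=0$, which is (A).\done

\section{Hyperplane Sections}\label{sec_sections}
\noindent{\bf Proof of Theorem \ref{thm_global}.}
Put $\mu=\mu_F$ and $m=n-1$. Parallel transport along a geodesic preserves the annihilator $y^\perp$ of its velocity. By (\ref{conormal}), it also preserves the restriction of $\mu$ to $y^\perp$.

This restriction determines an inner product on $y^\perp$. Indeed $\int\xi\otimes\xi\,\mu$, taken over a sphere in $y^\perp$, is well defined up to a positive factor. It is positive definite by (\ref{pos}). We take its inverse and fix the factor so that $\mu$ has mean value one on the unit sphere. In an orthonormal frame, $\mu|_{y^\perp}$ becomes a function on $S^{m-1}$. Its $O(m)$-orbit is constant along geodesics.

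Truncate this function to spherical harmonics of degree at most $k$. Any $O(m)$-invariant polynomial of the truncation is a smooth first integral, so it is constant. These polynomials separate orbits and $O(m)$ is compact. Hence all the restrictions are equivalent to a single function $\mu_0$ on $\R^m\setminus0$.

Let $G\subset O(m)$ be the stabiliser of $\mu_0$. It is also the stabiliser of the truncation of $\mu_0$ for large $k$. So, for fixed $x$, the frames $A:\R^m\to y^\perp$ with $\mu\circ A=\mu_0$ form a smooth principal $G$-bundle over the sphere $S^m$ of directions $y$. It is a reduction of the frame bundle of $S^m$. Let $\chi:S^{m-1}\to G$ be its clutching map. We claim that $\mu_0^{-2/(n+1)}$ is a positive definite quadratic form.

\smallskip
\emph{Case $m$ even.}
For a unit vector $\xi$, the map $u\mapsto\chi(u)\xi$ has degree $\pm2$, the Euler number of $S^m$. So it is onto and $G$ is transitive on $S^{m-1}$. Hence $\mu_0=|\xi|^{-n-1}$.

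\smallskip
\emph{Case $m$ odd.}
The even homotopy groups $\pi_{m-1}(G)$ of a compact Lie group are finite. So the bundle becomes trivial when it is pulled back by a smooth map $u\mapsto y(u)$ of $S^m$ of a suitable degree $d>0$. Let $A_u$ be a smooth section of the pull-back. For $\xi\neq0$, the map $u\mapsto A_u\xi$ takes values in $y(u)^\perp\setminus0$. It is therefore homotopic to $u\mapsto y(u)$ after a Euclidean identification, and has degree $d$.

Let $f$ be a power of $\mu$ which is smooth on $T_x^*M\setminus0$, and let $f_0$ be the same power of $\mu_0$. Let $p$ be a homogeneous polynomial such that $fp$ has degree $-n$. Then the form $fp\,\omega$ is closed. Pulling it back by $u\mapsto A_u\xi$ gives
\begin{equation}\label{degree}
f_0(\xi)\,P(\xi)=d\int_{S_x}fp\,\omega ,
\end{equation}
where $P(\xi)$ is the integral of the pull-back of $p\,\omega$. This $P$ is a polynomial in $\xi$.

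Since $n$ is even we may take $f=\mu^2$ and $p=|\xi|^{n+2}$. The right side of (\ref{degree}) is then non-zero, so $\mu_0$ has no zeros. Hence $\mu$ has none, and it is positive by (\ref{pos}). Put $N=\mu^{-1/(n+1)}$, and define $N_0$ likewise. The choices $(f,p)=(N^{-n},1)$ and $(N^{-n-2},|\xi|^2)$ show that $N_0^n$ and $N_0^{n+2}$ are polynomials. So $N_0^2$ is a rational function with a polynomial power, and is itself a polynomial. This proves the claim.

\smallskip
Thus $\sigma=\mu^{-2/(n+1)}$ is a positive definite quadratic form on every hyperplane of $T_x^*M$. As $m\geq2$, it satisfies the parallelogram law, and so it is quadratic on $T^*_xM$. Therefore $\CC\mu$ is the norm of a compatible Riemannian metric $g$. By Theorem \ref{thm_corr}, $F$ differs from it by a closed one-form.\done

\section{Examples}\label{sec_examples}
\subsection{Metrics of the form (B)}
Let $\sigma$ be a solution of (\ref{metr}) on $(M,g)$ which is not proportional to $g^{-1}$. For every smooth positive function $f$,
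\[
F(x,y)=\int_{|\xi|=1}|\xi(y)|\,f(\sigma^{ab}\xi_a\xi_b)\,\omega
\]
is a Finsler metric with the geodesics of $g$. The choices $f(t)=(1+\varepsilon t)^{-(n+1)/2}$ give Levi-Civita's Riemannian metrics. So one additional compatible Riemannian metric produces a family of Finsler metrics which depends on an arbitrary function.

\subsection{Rank one symmetric spaces}
Hilbert's fourth problem has a natural analogue on the other rank one symmetric spaces (compare the problem list \cite{AP}). It has only trivial solutions, even locally.

\begin{corollary}
Let $g$ be the standard metric on a connected open subset of a rank one symmetric space of non-constant curvature. Every Finsler metric with the geodesics of $g$ equals $c\sqrt g+\beta$, where $c$ is a constant and $\beta$ is a closed one-form.
\end{corollary}
\noindent{\bf Proof.}
It suffices to show that $K(\xi)=0$ for all $\xi$. For then $\phi$ is constant on the fibres by (\ref{consist}), and hence constant by (\ref{conormal}).

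Any two tangent vectors are tangent to a totally geodesic complex projective or complex hyperbolic plane, so we may work in that plane. Choose a unitary frame $\xi,J\xi,e,Je$ such that $\eta=aJ\xi+be$. Up to a non-zero factor,
\[
R(\xi\wedge\eta)=\xi\wedge\eta+J\xi\wedge J\eta+2a\,(\xi\wedge J\xi+e\wedge Je)\equiv b\,J\xi\wedge Je+2a\,e\wedge Je
\]
modulo $\xi\wedge V$. This vanishes only if $\eta=0$.\done

\section{Outlook}
It is natural to expect that Theorem \ref{thm_three} holds for every $n\geq3$. Theorem \ref{thm_global} confirms this when the geodesic flow has no first integrals. If it is true, Theorem \ref{thm_riem} classifies all Douglas metrics beyond surfaces at generic points. The first missing step is an analogue of Lemma \ref{lem_top}. One would have to show that a curvature tensor satisfying (\ref{consist}) for an admissible $\mu$ also satisfies it for a positive definite quadratic form. Our proof for $n=3$ rests on invariant planes forced by an Euler class, and we have no substitute for them in higher dimensions.

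\begin{thebibliography}{99}
\bibitem{AP} J. C. \'Alvarez Paiva, Some problems on Finsler geometry, in \emph{Handbook of Differential Geometry}, Vol. II, Elsevier (2006), 1--33.
\bibitem{APB} J. C. \'Alvarez Paiva and G. Berck, Finsler surfaces with prescribed geodesics, arXiv:1002.0243.
\bibitem{BM} S. B\'acs\'o and M. Matsumoto, On Finsler spaces of Douglas type. A generalization of the notion of Berwald space, Publ. Math. Debrecen {\bf 51} (1997), 385--406.
\bibitem{BDE} R. Bryant, M. Dunajski and M. Eastwood, Metrisability of two-dimensional projective structures, J. Differential Geom. {\bf 83} (2009), 465--499.
\bibitem{BuMu} I. Bucataru and Z. Muzsnay, Projective metrizability and formal integrability, SIGMA {\bf 7} (2011), 114.
\bibitem{Bus} H. Busemann, Problem IV: Desarguesian spaces, Proc. Sympos. Pure Math. {\bf 28} (1976), 131--141.
\bibitem{CMS} M. Crampin, T. Mestdag and D. J. Saunders, The multiplier approach to the projective Finsler metrizability problem, Differential Geom. Appl. {\bf 30} (2012), 604--621.
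\bibitem{Dou} J. Douglas, Solution of the inverse problem of the calculus of variations, Trans. Amer. Math. Soc. {\bf 50} (1941), 71--128.
\bibitem{DY} X. Duanmu and G. Yang, Global metrizability on sprays of scalar curvature, arXiv:2609.18292.
\bibitem{DE} M. Dunajski and M. Eastwood, Metrisability of three-dimensional path geometries, Eur. J. Math. {\bf 2} (2016), 809--834.
\bibitem{EM} M. Eastwood and V. S. Matveev, Metric connections in projective differential geometry, in \emph{Symmetries and Overdetermined Systems of Partial Differential Equations}, IMA Vol. Math. Appl. {\bf 144}, Springer (2008).
\bibitem{Gr} M. Gromov, A geometrical conjecture of Banach, Math. USSR-Izv. {\bf 1} (1967), 1055--1064.
\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer (1983).
\bibitem{IMN} S. Ivanov, D. Mamaev and A. Nordskova, Banach's isometric subspace problem in dimension four, Invent. Math. {\bf 233} (2023), 1393--1425.
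\bibitem{KM} V. Kiosak and V. S. Matveev, Proof of the projective Lichnerowicz conjecture for pseudo-Riemannian metrics with degree of mobility greater than two, Comm. Math. Phys. {\bf 297} (2010), 401--426.
\bibitem{KN} S. Kobayashi and K. Nomizu, \emph{Foundations of Differential Geometry}, Vol. I, Interscience (1963).
\bibitem{Kol} A. Koldobsky, \emph{Fourier Analysis in Convex Geometry}, Amer. Math. Soc. (2005).
\bibitem{LC} T. Levi-Civita, Sulle trasformazioni delle equazioni dinamiche, Ann. Mat. Pura Appl. {\bf 24} (1896), 255--300.
\bibitem{LSS} B. Li, Y. Shen and Z. Shen, On a class of Douglas metrics, Studia Sci. Math. Hungar. {\bf 46} (2009), 355--365.
\bibitem{LY} X. Lu and K. Yang, A solution to Banach's isometric conjecture, preprint (2026).
\bibitem{MM} V. S. Matveev and P. Mounoud, Gallot--Tanno theorem for closed incomplete pseudo-Riemannian manifolds and applications, Ann. Global Anal. Geom. {\bf 38} (2010), 259--271.
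\bibitem{Pog} A. V. Pogorelov, \emph{Hilbert's Fourth Problem}, Winston and Wiley (1979).
\bibitem{Rap} A. Rapcs\'ak, \"Uber die bahntreuen Abbildungen metrischer R\"aume, Publ. Math. Debrecen {\bf 8} (1961), 285--290.
\bibitem{Sz} Z. I. Szab\'o, Positive definite Berwald spaces, Tensor (N.S.) {\bf 35} (1981), 25--39.
\end{thebibliography}
\end{document}
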